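\documentclass{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage[colorlinks]{hyperref}

\numberwithin{section}{part}
\numberwithin{equation}{part}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Prj}{\mathbb{P}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\MM}{\mathbb{M}}
\newcommand{\sh}[1]{\mathcal{#1}}
\newcommand{\cat}[1]{\mathbf{#1}}
\newcommand{\lie}[1]{\mathfrak{#1}}
\newcommand{\OO}{\sh{O}}
\newcommand{\on}{\operatorname}
\newcommand{\Bun}{\on{Bun}}
\newcommand{\Gr}{\on{Gr}}
\newcommand{\LS}{\on{LS}}
\newcommand{\Hom}{\on{Hom}}
\newcommand{\End}{\on{End}}
\newcommand{\Sym}{\on{Sym}}
\newcommand{\ind}{\on{ind}}
\newcommand{\Kil}{\on{Kil}}
\newcommand{\Nilp}{\on{Nilp}}
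\newcommand{\SSu}{\on{SS}}
\newcommand{\QC}{\cat{QCoh}}
\newcommand{\Rep}{\cat{Rep}}
\newcommand{\KL}{\cat{KL}}
\newcommand{\Ran}{\mathrm{Ran}}
\newcommand{\crit}{\mathrm{crit}}
\newcommand{\irr}{\mathrm{irr}}

\title[Metaplectic geometric Langlands at cointegral levels]
{Metaplectic geometric Langlands at cointegral levels\\ via the twisted Satake equivalence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The \emph{twisted geometric Satake equivalence} of Finkelberg--Lysenko and Reich gives Hecke functors on twisted $D$-modules over the stack of $G$-bundles on a curve, indexed by the representations of a twisted dual group. The \emph{metaplectic geometric Langlands correspondence} predicts that they decompose this category, with multiplicity one, over the stack of local systems for that group. It is the form which the quantum Langlands correspondence takes at rational levels.

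We prove the quasi-coherent form of this correspondence, for every reductive group and every curve of genus at least two, at the definite levels whose Langlands dual level is even integral. For a simply laced adjoint group these are all the levels $-h\pm 1/n$. At positive level, quasi-coherent sheaves on the entire stack of local systems embed fully faithfully in twisted $D$-modules, and the structure sheaf goes to the sheaf of twisted differential operators. The image contains every direct image from a quasi-compact open substack. For semisimple groups the embedding is an equivalence over the irreducible local systems.
\end{abstract}

\maketitle
\tableofcontents

\part*{Introduction}

Our main result, Theorem~\ref{main theorem}, is a spectral decomposition of twisted $D$-modules on $\Bun_G$. It comes from combining Reich's twisted factorizable Satake equivalence \cite{Re} with the localization theorem for Kac--Moody modules of \cite{ABC}. Here we describe the result, its place among earlier work, and the tools of the proof.

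Let $G$ be a connected reductive group over $\C$ and $X$ a smooth connected projective curve of genus $g\geq 2$. Let $b$ be a positive definite Weyl-invariant form on the coweights of $G$. We call it \emph{cointegral} if the inverse form on the weights is even integral. For $G$ simple and adjoint, the levels $\kappa_\pm=\kappa_\crit\pm b$ so obtained are the numbers $-h^\vee\pm1/n$, with $n$ any positive multiple of the lacing number. At these levels the twisted dual group is $G$ itself. Write $\cat D_\pm(\Bun_G)$ for the categories of twisted $D$-modules, $\sh D_\pm$ for the sheaves of twisted differential operators, and $\LS_G$ for the stack of de Rham local systems. We show that the Hecke functors come from an action of $\QC(\LS_G)$ and that
\begin{equation*}
 \QC(\LS_G)\longrightarrow\cat D_+(\Bun_G),\qquad \sh F\longmapsto\sh F*\sh D_+
\end{equation*}
is fully faithful. Its image contains every twisted $D$-module that is pushed forward from a quasi-compact open substack. For semisimple $G$ it is an equivalence over the irreducible locus, so that each irreducible local system has exactly one Hecke eigensheaf, up to tensoring with a complex of vector spaces.

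The Satake equivalence was twisted by Finkelberg--Lysenko \cite{FL}. Reich made the result factorizable, and closed his paper with a local form of quantum Langlands duality. Gaitsgory--Lysenko \cite{GL} then posed the global problem and conjectured the spectral action, whose Betti analogue was recently constructed by Park \cite{Pa}. The global correspondence is a theorem in the untwisted case \cite{GR}, and a recent preprint \cite{OAI} proves it at irrational levels. For the remaining levels there is work of Bogdanova on Whittaker coefficients and on the Betti functor \cite{Bo1,Bo2}. We know of no earlier description of $\QC(\LS)$, for a nonabelian group, in terms of $D$-modules with a nontrivial twisting of finite order.

We use two main tools. The first is local: at a cointegral level, the action of the twisted Satake category on the vacuum module identifies $\Rep(G)$ with the \emph{whole} Kazhdan--Lusztig category, factorizably (Theorem~\ref{local equivalence}). Kac--Moody localization is therefore nothing but the Hecke action on $\sh D$. Since localization is a quotient functor on each quasi-compact open substack, no multiplicity can exceed one. That $\Rep(G)$ should appear at these levels is suggested by the Kazhdan--Lusztig equivalence \cite{KL} at $q=\pm1$. The proposal to build Hecke eigensheaves from Kac--Moody modules at such levels comes from the work of Creutzig--Gaiotto and Frenkel--Gaiotto \cite{CG,FGo}.

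The second tool is a Tannakian criterion (Proposition~\ref{criterion}), which produces the spectral action from the vanishing of a few exterior powers. After that, what remains is to show that no multiplicity is zero. We do this by parabolic induction for reducible local systems, and by conservation of characteristic cycles for irreducible ones. Neither opers nor Whittaker sheaves appear, and the main theorem does not depend on \cite{GR}.

The full conjecture identifies all of $\cat D_+(\Bun_G)$ with ind-coherent sheaves of nilpotent singular support, of which $\QC(\LS_G)$ is the tempered part. We do not prove that extension, nor do we treat the other rational levels. Section~\ref{s:remains} says precisely what is missing.

\part{Prelude on twisted $D$-modules}

We collect here the results that we take from the literature, and prove one lemma about $\sh D_-$. Categories are cocomplete DG categories and functors are derived. A \emph{localization} is a colimit-preserving functor with fully faithful right adjoint. We fix a maximal torus $T\subset G$, with Weyl group $W$, coweight lattice $\Lambda_T$ and weight lattice $\Lambda^T$.

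\section{Cointegral levels}

A \emph{level} is a $W$-invariant symmetric form on $\Lambda_T\otimes\C$. It determines a Kac--Moody algebra, and twistings on the factorizable grassmannian and on $\Bun_G$. The Killing form $\Kil$ corresponds to the line bundle $\det R\Gamma(X,\lie g_E)^{-1}$, and $\kappa_\crit=-\frac12\Kil$.

\begin{defn}
A positive definite rational level $b$ is \emph{cointegral} if $b^{-1}$ is an even integral form on $\Lambda^T$. We fix such a $b$ and put $\kappa_\pm=\kappa_\crit\pm b$.
\end{defn}

The same $b$ is cointegral for every Levi subgroup. For a root $\alpha$, the number $n_\alpha=b^{-1}(\alpha,\alpha)/2$ is a positive integer, and $W$-invariance gives
\begin{equation}\label{eq:n alpha}
 b^{-1}(\alpha)=n_\alpha\check\alpha,\qquad b(\check\alpha,\check\alpha)=2/n_\alpha.
\end{equation}

\begin{thm}[\cite{Re}; {\cite[\S9]{GL}}]\label{satake}
Let $\beta$ be a rational level and $Q(\lambda)=\exp(\pi i\beta(\lambda,\lambda))$. Let $H$ be the reductive group with weight lattice $\Lambda^\sharp=\{\lambda\in\Lambda_T\mid\beta(\lambda,\Lambda_T)\subset\Z\}$ and roots $\on{ord}(Q(\check\alpha))\,\check\alpha$. There is a factorizable monoidal functor $V\mapsto\sh S_V$ to spherical $D$-modules of level $\kappa_\crit+\beta$ on the grassmannian. Its source is $\Rep(H)$, twisted by a $Z(H)$-gerbe on $X$ and by the sign $Q|_{\Lambda^\sharp}$.

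Irreducible representations go to minimal extensions from orbits, and the hyperbolic restriction of $\sh S_V$ to $t^\mu$ is the weight space $V(\mu)$ in degree $\langle2\rho,\mu\rangle$. More generally, the normalized Jacquet functor of a parabolic subgroup corresponds, factorizably, to restriction to the matching Levi subgroup of $H$.
\end{thm}

\begin{lem}
For $\beta=-b$, the map $b$ identifies the root datum of $H$ with that of $G$, and the sign and the gerbe are trivial.
\end{lem}

\begin{proof}
Since $b^{-1}\Lambda^T\subset\Lambda_T$, we have $\Lambda^\sharp=b^{-1}\Lambda^T$. By \eqref{eq:n alpha} the roots of $H$ are the $b^{-1}(\alpha)$. Since $b$ is even on $\Lambda^\sharp$, the sign is trivial. The class of the gerbe in $H^2(X,Z(H))=Z(H)$ is detected by the characters $\lambda\in\Lambda^\sharp$. Its image under $\lambda$ is the class of the twisting on $\Gr_{T,X}^\lambda\cong X$, which is the power $\pm b(\lambda,\lambda)/2$ of $\Omega_X$. This power is an integer.
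\end{proof}

We fix a trivialization of the gerbe and a square root of $\Omega_X$. The element $t^\mu$ of the affine Weyl group translates weights of level $-b$ by $\nu(\mu)$, where $\nu=\pm b$ according to one's conventions. We identify $H$ with $G$ by means of $\nu$.

\section{Hecke functors and local systems}\label{s:hecke}

Let $\cat D_\pm(U)$ be the category of left $D$-modules of level $\kappa_\pm$ on an open substack $U\subset\Bun_G$. The forgetful functor to $\QC(U)$ has a left adjoint $\ind$. We put $\sh D_\pm=\ind(\OO)$, so that $\Hom(\sh D_\pm,M)=\Gamma(\Bun_G,M)$.

From now on $U$ is always quasi-compact, and we regard $\cat D_\pm(U)$ as a full subcategory of $\cat D_\pm(\Bun_G)$ through $j_*$. It consists of the objects whose fibers vanish at all field-valued points outside $U$. An object lying in some $\cat D_\pm(U)$ is a \emph{$*$-extension}. By \cite{DG1}, applied to a root gerbe, the functor $\Gamma(U,-)$ preserves colimits and has finite cohomological dimension, and $\cat D_\pm(U)$ is compactly generated by inductions of coherent sheaves. As $\kappa_++\kappa_-=2\kappa_\crit$, the two twistings are opposite. Hence $\cat D_+(U)$ and $\cat D_-(U)$ are dual, and
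\begin{equation}\label{eq:pairing}
 \langle M,\ind\sh F\rangle=\Gamma(U,M\otimes\sh F),\qquad
 \langle\ind\sh F,N\rangle=\Gamma(U,\sh F\otimes N).
\end{equation}
The pairing of two objects on $\Bun_G$ is defined as soon as one of them is a $*$-extension.

Let $\cat R$ be the symmetric monoidal category freely generated by a tensor functor
\begin{equation*}
 \Rep(G)\to\cat R\otimes\cat D(X),\qquad V\mapsto\sh E_V;
\end{equation*}
see \cite[\S\S8, 11]{AGKRRV}. We also write $\sh E_V$ for the underlying object of $\cat R\otimes\QC(X)$, and for its analogue over $X^I$ when $V$ is a representation of $G^I$. The category $\cat R$ is rigid. It is compactly generated by the \emph{tautological objects} $\Gamma(X^I,\sh E_V\otimes\sh L)$, where $V$ is finite-dimensional and $\sh L$ is a line bundle.

Theorem~\ref{satake} gives an action $*$ of $\cat R$ on $\cat D_-(\Bun_G)$. Since $\sh S_V$ has bounded support, every compact $r\in\cat R$ has \emph{finite range}. By this we mean that for each $U$ there is a $U'$ such that $r*\cat D_-(U)\subset\cat D_-(U')$ and such that $(r*M)|_U$ depends only on $M|_{U'}$.

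There are monoidal functors
\begin{equation}\label{eq:spectral localization}
 \Rep(G)_\Ran\to\cat R\to\QC(\LS_G),
\end{equation}
where the first category is the colimit of the $\Rep(G)_{X^I}$. Their composite is a localization \cite[Proposition 4.3.4]{Ga1}. To say that $\QC(\LS_G)$ acts is therefore to say that the kernel of this composite acts by zero.

We need the following standard facts about $\LS=\LS_G$.
\begin{enumerate}
\item It is quasi-smooth, and affine over some $U\subset\Bun_G$ \cite[\S10]{AG}. So it has enough vector bundles, every closed subset supports a Koszul complex, and $\QC(\LS)$ is compactly generated by perfect complexes. These form the thick closure of the tautological objects.
\item Its connected components are irreducible and correspond to the torsion elements of $\pi_1(G)$ \cite[\S2.11]{BD}. The open substack $\LS^\irr$ of irreducible local systems is dense and has smooth classical truncation.
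\item Its classical truncation is $R/G$, where $R$ has a quasi-projective good quotient $\MM$ \cite{Si}. The closed orbits in the fibers over $\MM$ are the semisimple local systems. The irreducible ones are stable for $G/Z(G)$.
\end{enumerate}

\section{The sheaf of differential operators}

The following weight argument is of the kind used in \cite{Te} and \cite{DG2}.

\begin{lem}\label{weights}
The object $\sh D_-$ is a $*$-extension. It is nonzero on every component of $\Bun_G$ of torsion degree.
\end{lem}

\begin{proof}
Let $E$ be a bundle over an algebraically closed field, with Harder--Narasimhan coweight $\lambda$. Let $\gamma$ be either a central cocharacter of $G$, or a positive multiple of the fundamental coweight of a simple root $\alpha_i$ with $\langle\alpha_i,\lambda\rangle>2g-2$. In the second case $E$ reduces to the corresponding Levi subgroup, since the obstruction groups vanish. In both cases $\gamma$ acts on $E$, with weights $\geq0$ on $H^0(\lie g_E)$ and $\leq0$ on $H^1(\lie g_E)$.

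The fiber of $\sh D_-$ at $E$ has a filtration with associated graded $\Sym(R\Gamma(\lie g_E)[1])$. By Riemann--Roch its weights are at most
\begin{equation*}
 \sum_{\alpha>0}\langle\alpha,\gamma\rangle\bigl(\langle\alpha,\lambda\rangle+1-g\bigr)
 =\tfrac12\Kil(\gamma,\lambda)-(g-1)\langle2\rho,\gamma\rangle.
\end{equation*}
On the other hand, $\gamma$ has weight $-\Kil(\gamma,\lambda)$ on $\det R\Gamma(\lie g_E)^{-1}$. So on the cohomology of the fiber of any module of level $\kappa_-$ it has the single weight
\begin{equation*}
 -\kappa_-(\gamma,\lambda)=\tfrac12\Kil(\gamma,\lambda)+b(\gamma,\lambda).
\end{equation*}
The fiber therefore vanishes if $b(\gamma,\lambda)+(g-1)\langle2\rho,\gamma\rangle>0$. Such a $\gamma$ exists unless $E$ has torsion degree and all $\langle\alpha_i,\lambda\rangle\leq2g-2$. These remaining bundles lie in a quasi-compact open substack.

Every component contains a stable bundle. On a slice through one, $\sh D_-$ is the Koszul complex of the sheaf of differential operators for the Lie algebra of $Z(G)$. In torsion degree the twisting has central weight zero, so the differential vanishes.
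\end{proof}

Let $r\in\cat R$ be compact. Then $r*\sh D_-$ lies in $\cat D_-(U)$ for large $U$. It is compact there, because $\Hom(r*\sh D_-,M)=\Gamma(\Bun_G,r^\vee*M)$ and $r^\vee$ has finite range. For the same reason $\sh E_V*\sh D_-$ is compact in $\cat D_-(U)\otimes\QC(X^I)$. Compact objects are \emph{coherent}, meaning that on each smooth affine chart they are bounded with finitely generated cohomology.

\part{The Kazhdan--Lusztig category as a Satake category}

Let $\KL$ be the factorization category of $G(\widehat\OO)$-integrable Kac--Moody modules of level $\kappa_-$, as in \cite{ABC}. Its fiber at a point is compactly generated by the Weyl modules $\VV(V)$, induced from representations $V$ of $G$. We write $\VV$ for the vacuum module. In this part we show that $V\mapsto\sh S_V*\VV$ is an equivalence, first at a point and then over $X^I$.

\section{The absolute equivalence}

\begin{prop}\label{weyl irreducible}
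If $V$ is irreducible then so is $\VV(V)$. For all $V,V'$, induction gives an isomorphism of derived $\Hom$ complexes $\Hom_G(V,V')\cong\Hom(\VV(V),\VV(V'))$.
\end{prop}

\begin{proof}
The center of $\lie g$ contributes an irreducible Fock module, so we may take $\lie g$ simple. Let $V$ have highest weight $\lambda$. We use Jantzen's determinant formula for generalized Verma modules \cite[\S2]{GK}. It says that, as functions of the level, the determinants of the contravariant form on the weight spaces of $\VV(V)$ vanish at a noncritical level to the orders given by the coefficients of
\begin{equation*}
 \sum_{\gamma}\chi(\lambda-r_\gamma\gamma),\qquad r_\gamma=\langle\lambda+\hat\rho,\check\gamma\rangle.
\end{equation*}
Here $\gamma=\alpha+m\delta$ runs over the real roots with $m>0$ and $r_\gamma\in\Z_{>0}$, and $\chi(\mu)$ is the alternating sum of the characters of the Verma modules of highest weights $w\cdot\mu$, for $w\in W$.

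Put $N=\langle\lambda+\rho,\check\alpha\rangle$. By \eqref{eq:n alpha} we have $r_\gamma=N-m/n_\alpha$. The terms that occur thus have $m=n_\alpha j$ with $0<j<N$, and are
\begin{equation*}
 \chi\bigl(\lambda-(N-j)\alpha-n_\alpha j(N-j)\delta\bigr).
\end{equation*}
The dot action of $s_\alpha$ exchanges the arguments for $j$ and $N-j$, and it changes the sign of $\chi$. So the sum is zero and $\VV(V)$ is irreducible.

It follows that each Weyl module is isomorphic to its contragredient, which as a $G(\widehat\OO)$-module is coinduced from $G$. Hence $\Hom_{G(\widehat\OO)}(V,\VV(V'))=\Hom_G(V,V')$.
\end{proof}

\begin{prop}\label{global sections}
For finite-dimensional $V$ we have $\sh S_V*\VV\cong\VV(V)$.
\end{prop}

\begin{proof}
The left side is the complex of global sections of $\sh S_V$, as a right $D$-module on $\Gr_G$. At negative level this functor is exact \cite[\S7.15]{BD}, \cite{FG}. (The proof in \cite{FG} needs only that the vacuum module of the opposite level $\kappa_+$ be projective. This holds for reductive $G$ as well, because every other Weyl module of that level has positive conformal weight.) So $\sh S_V*\VV$ is a finite sum of Weyl modules, and it suffices to find its character.

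Define the \emph{numerator} of a graded module by multiplying its character by $\prod_{\gamma>0}(1-e^{-\gamma})$, the product over positive affine roots with multiplicity, and then setting $e^\delta=1$. It is unaffected by shifts of the energy grading. The numerator of $\VV(V)$ is $\on{ch}(V)\cdot\Delta$, where $\Delta=\prod_{\alpha>0}(1-e^{-\alpha})$.

Filter $\sh S_V$ by Iwahori orbits. The piece for the orbit $j\colon C\to\Gr_G$ through $t^\mu$ is $j_*\omega_C$ tensored with the $!$-stalk at $t^\mu$. By $T$-invariance, this stalk has the same Euler characteristic as the hyperbolic restriction. That is $(-1)^{\langle2\rho,\mu\rangle}\dim V(\nu(\mu))$ for $\mu\in\Lambda^\sharp$, and zero otherwise.

Each root $\gamma$ tangent to $C$ contributes $-e^{-\gamma}/(1-e^{-\gamma})=1/(1-e^\gamma)$ to the Euler character of $\Gamma(j_*\omega_C)$. So this complex has the same numerator as the sections of the delta function at $t^\mu$, which form the $t^\mu$-translate of $\VV$. The affine Weyl denominator is anti-invariant, and the shifted level is $-b$. That numerator is therefore $(-1)^{\langle2\rho,\mu\rangle}e^{\nu(\mu)}\Delta$. Summing over $\mu$ gives $\on{ch}(V)\cdot\Delta$.
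\end{proof}

\section{The relative equivalence}

\begin{thm}\label{local equivalence}
For every $I$, the functor $\Rep(G)_{X^I}\to\KL_{X^I}$ given by $V\mapsto\sh S_V*\VV$ is an equivalence.
\end{thm}

\begin{proof}
We use ULA objects as in \cite{Re} and \cite[Appendix B]{Ra}. An object of a $\cat D(X^I)$-module category is ULA if inner $\Hom$ out of it preserves colimits and is $\cat D(X^I)$-linear. The source is generated over $\cat D(X^I)$ by the finite-dimensional representations $V$ of $G^I$, which are ULA. The vacuum is ULA, and convolution with $\sh S_V$ has the linear right adjoint given by convolution with $\sh S_{V^*}$. So the images of the generators are ULA.

Our functor thus has a colimit-preserving, $\cat D(X^I)$-linear right adjoint. The unit and counit can then be tested on fibers at geometric points of $X^I$, by the Cousin filtration. By factorization, each fiber of the functor is a tensor product of copies of the absolute one. This is an equivalence by Propositions~\ref{weyl irreducible} and~\ref{global sections}.
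\end{proof}

For $V\in\Rep(G^I)$ and $x\in X^I$, let $\sh V_x$ be the vector bundle on $\Bun_G$ associated with $V$ and the fibers of the universal bundle at $x$. Our one global input is the following theorem, which holds at every level.

\begin{thm}[{\cite[\S\S10--13 and Theorem 13.4.2]{ABC}}]
The localization functor $\KL_\Ran\to\cat D_-(\Bun_G)$ commutes with the spherical Hecke action and takes the Weyl module $\VV(V)$ at $x$ to $\ind(\sh V_x)$. Its composite with restriction to any quasi-compact open substack is a localization.
\end{thm}

\begin{cor}\label{quotient}
We have $\sh E_{V,x}*\sh D_-\cong\ind(\sh V_x)$. For every $U$, the functor $\Rep(G)_\Ran\to\cat D_-(U)$ given by $r\mapsto(r*\sh D_-)|_U$ is a localization. An object of $\cat R$ which has finite range and kills $\sh D_-$ acts by zero on $\cat D_-(\Bun_G)$.
\end{cor}

\begin{proof}
Only the last claim is new. Such an object kills every $r*\sh D_-$, and every twisted $D$-module agrees on any given $U'$ with one of these.
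\end{proof}

\part{The spectral action}

Fix a faithful representation $V$ of $G$ and write $\sh E=\sh E_V$. For a finite map $f\colon X\to\Prj^1$, put $D=f^{-1}(\infty)$ and
\begin{equation*}
 C_m=\Gamma(X,\sh E(mD))\in\cat R.
\end{equation*}
For $m\gg0$ the image of $C_m$ on $\LS$ is a vector bundle, so a high exterior power of it vanishes. We show that this relation, which recalls the vanishing conjecture of \cite{FGV}, accounts for the entire kernel of \eqref{eq:spectral localization}. Then we verify it on $\sh D_-$.

\section{A Tannakian criterion}

In this section $\cat A$ is a compactly generated symmetric monoidal category with compact unit. To \emph{pass to a cover} is to replace $\cat A$ by the modules over a commutative algebra $A$ for which $A\otimes-$ is conservative. The first lemma is Deligne's argument \cite[\S7]{De}.

\begin{lem}\label{deligne}
Let $C\in\cat A$ be dualizable with $\bigwedge^NC=0$. After decomposing $\cat A$ as a finite product and passing to covers, $C$ is a finite sum of copies of the unit.
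\end{lem}

\begin{proof}
The categorical dimension $d$ of $C$ satisfies $\binom dN=0$ in $H^0\End(1)$. After decomposing $\cat A$, it is an integer with $0\leq d<N$. The partial trace of the antisymmetrizer over $N-1$ factors is $(d-1)\cdots(d-N+1)/N!$ times the identity of $C$. So if $d=0$ then $C=0$.

Suppose $d>0$. Let $\delta\colon1\to C\otimes C^\vee$ be the coevaluation and put $A=\Sym(C\oplus C^\vee)/(\delta-1)$. This algebra has the direct summand $\varinjlim_n\Sym^nC\otimes\Sym^nC^\vee$. The map from the unit to the $n$th term is a coevaluation, and it splits because $\dim\Sym^nC=\binom{d+n-1}n\neq0$. Testing on compact objects, we see that $A\otimes-$ is conservative. Over $A$ we have $C=1\oplus C'$, with $\dim C'=d-1$ and $\bigwedge^{N-1}C'=0$. We conclude by induction.
\end{proof}

\begin{prop}\label{criterion}
Let $F\colon\cat R\to\cat A$ be a tensor functor. Choose two maps $f$ with disjoint ramification loci in $X$. Suppose that for each of them there is an $m$ such that $F(C_{m-1})$ and $F(C_m)$ are killed by an exterior power. Then $F$ kills the kernel of $\cat R\to\QC(\LS)$.
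\end{prop}

\begin{proof}
The conclusion can be checked on a cover, so we may assume these objects free. We omit $F$ from the notation. The resolution of the diagonal of $\Prj^1$ gives
\begin{equation*}
 (f_*\sh E)(m)=\on{cone}\bigl(C_{m-1}\otimes\OO(-1)\to C_m\otimes\OO\bigr).
\end{equation*}
The arrow is a pencil of matrices with entries in $H^0\End(1)$. If $\Aff$ is the affine space of such pencils, we get a tensor functor $\QC(\Aff)\to\cat A$. It takes the cone $\sh K$ of the universal pencil on $\Aff\times\Prj^1$ to $(f_*\sh E)(m)$.

A high exterior power of $f_*\sh E$ vanishes. Indeed, on the Galois closure of $f$, this object has a filtration by $\deg f$ pullbacks of $\sh E$ tensored with line bundles. On the other hand, every $\bigwedge^N\sh K$ with $N>0$ has nonzero fiber at each point where the pencil is not injective. So the residue fields of those points are killed. Hence so are the residue fields of the points of their image $Z\subset\Aff$, and therefore all complexes supported on $Z$ \cite{Ne}.

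We may thus pass to an affine cover of $\Aff\setminus Z$, over which $\sh K$ is a vector bundle. Then $f_*\sh E$ is, locally on $\Prj^1$, a retract of a finite free module. Where $f$ is \'etale, $\sh E$ is a summand of $f^*f_*\sh E$. Using both maps, we find that $\sh E$ is locally on $X$ a retract of a finite free module. Since $V$ is faithful and $G$ is reductive, the same holds for every $\sh E_{V'}$ with $V'$ finite-dimensional.

Let $B=\tau^{\leq0}\End(1)$, a connective commutative algebra. For a classical affine scheme $S$, the $\infty$-category of retracts of finite free modules in $\cat A\otimes\QC(S)$ is that of vector bundles on $S\times\on{Spec}B$. This is because the unit is compact and mapping spaces see only the connective truncation. Apply this to small open subsets of $X$ and to the infinitesimal neighborhoods of the diagonals in their powers. We see that $V'\mapsto\sh E_{V'}$ lifts to a tensor functor into vector bundles with connection on $X\times\on{Spec}B$. This is a $B$-point of $\LS$. By the universal property of $\cat R$, the functor $F$ factors as $\cat R\to\QC(\LS)\to B\text{-}\cat{mod}\to\cat A$.
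\end{proof}

\section{Nilpotence and exterior powers}

A subbundle of a vector bundle has finite rank. We need a version of this fact in which injectivity is replaced by nilpotence of the kernel.

\begin{lem}\label{exterior}
Let $\cat R$ act on a category containing an object $P$. Let $C'\xrightarrow{\phi}C\to F$ be an exact triangle in $\cat R$, with $\bigwedge^{e+1}F=0$ and $\phi^{\otimes k}*P=0$. Then $(\bigwedge^NC)*P=0$ for $N\gg0$.
\end{lem}

\begin{proof}
Consider the graded algebras $A'=\bigoplus_N\bigwedge^NC'$ and $A=\bigoplus_N\bigwedge^NC$, which are commutative for the sign rule. For a graded $A'$-module $M$, let $\Theta M$ be the cone of the multiplication $C'^{\otimes k}\otimes M\to M$, where $C'$ has degree one. Then $\Theta M=M\otimes_{A'}\Theta A'$, so $\Theta$ takes $A$-modules to $A$-modules. On an $A$-module the multiplication factors through $\phi^{\otimes k}$. Therefore each map
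\begin{equation*}
 (\Theta^jA)_N*P\to(\Theta^{j+1}A)_N*P
\end{equation*}
is split injective. It suffices to show that $A_N\to(\Theta^{e+1}A)_N$ is zero for $N\gg0$.

We claim that for each $j$ the map $(\Theta^jA')_N\to(\Theta^{j+1}A')_N$ is zero for $N\gg0$. It is enough to prove this when $C'$ is the generator of the free symmetric monoidal category on one object. That category consists of sequences of complexes of representations of the symmetric groups, and is semisimple. Up to the sign character, $A'$-modules in its heart are FI-modules, which are locally noetherian \cite{CEF}. So the finitely many cohomology modules of $\Theta^jA'$ are finitely generated. Multiplication by $C'^{\otimes k}$ is then surjective on cohomology in high degrees. The map to the cone is zero on cohomology there, and so is zero.

Finally, $A$ has a filtration by $A'$-modules with pieces $A'\otimes\bigwedge^iF$, for $0\leq i\leq e$. By the claim, for $N\gg0$ and $j\leq e$ the filtered map $(\Theta^jA)_N\to(\Theta^{j+1}A)_N$ is zero on the graded pieces. So it lowers the filtration by one, and the composite of $e+1$ such maps is zero.
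\end{proof}

\section{Vanishing}

\begin{lem}\label{uniform bound}
There is an integer $d$ such that
\begin{equation*}
 \Hom\bigl(\sh D_-,\Gamma(S,\sh E_{V'}\otimes\sh L)*\sh D_-\bigr)
\end{equation*}
lies in degrees $\leq d$, for every $I$, every affine open $S\subset X^I$, every line bundle $\sh L$ on $S$, and every finite-dimensional representation $V'$ of $G^I$.
\end{lem}

\begin{proof}
Choose $U$ with $\sh D_-\in\cat D_-(U)$, and let $d$ be its cohomological dimension. Let $M$ be the restriction to $U\times S$ of $(\sh E_{V'}\otimes\sh L)^\vee*\sh D_-$, a compact object of $\cat D_-(U)\otimes\QC(S)$. Our complex is $\Hom(M,\sh D_-\boxtimes\OO_S)$. By \eqref{eq:pairing} this equals $\Gamma(U\times S,M^\vee)$, where $M^\vee\in\cat D_+(U)\otimes\QC(S)$ is the dual compact object.

By Corollary~\ref{quotient}, the fiber of $M^\vee$ at a closed point $x\in S$ is $\ind(\sh V'_x)$, which lies in degrees $\leq0$. On a smooth affine chart $Y$ of $U$, the top cohomology of $M^\vee$ is a finitely generated $\sh D_Y\otimes\OO_S$-module. It has a simple quotient, on which $\OO_S$ acts by a character by Schur's lemma. So it has a nonzero fiber at some $x$. Hence $M^\vee$ lies in degrees $\leq0$.
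\end{proof}

\begin{thm}\label{spectral action}
The Hecke action on $\cat D_-(\Bun_G)$ factors through $\QC(\LS)$.
\end{thm}

\begin{proof}
Let $\phi_m\colon C_{-m}\to C_m$ be the natural map. Then $\phi_m^{\otimes k}*\sh D_-$ is a class in
\begin{equation*}
 H^0\Hom\bigl(\sh D_-,(C_{-m}^\vee\otimes C_m)^{\otimes k}*\sh D_-\bigr),
\end{equation*}
and these classes are compatible as $m$ grows. By Serre duality, $C_{-m}^\vee=\Gamma(X,\sh E^\vee\otimes\Omega_X(mD))[1]$. For fixed $k$, the targets all lie in one $\cat D_-(U')$, where $\sh D_-$ is compact. So the colimit of these groups over $m$ is the group $H^k$ of a complex as in Lemma~\ref{uniform bound}, with $S=(X\setminus D)^{2k}$. Taking $k=d+1$, we find that $\phi_m^{\otimes k}*\sh D_-=0$ for all large $m$.

The cone of $\phi_m$ is a finite extension of fibers of $\sh E$, so it is killed by an exterior power. By Lemma~\ref{exterior}, some $\bigwedge^NC_m$ kills $\sh D_-$. By Corollary~\ref{quotient} it acts by zero. Let $\cat A$ be the quotient of $\cat R$ by the ideal generated by these compact objects, for two maps $f$ and all large $m$. Proposition~\ref{criterion} shows that this ideal contains the kernel of $\cat R\to\QC(\LS)$.
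\end{proof}

\part{The metaplectic equivalence}

Define $\Phi\colon\QC(\LS)\to\cat D_-(\Bun_G)$ by $\Phi(\sh F)=\sh F*\sh D_-$, and let $\Psi$ be its right adjoint. Both commute with the action of perfect complexes. By Corollary~\ref{quotient}, the restriction $\Phi_U$ of $\Phi$ to each $U$ is a localization. Hence
\begin{equation}\label{eq:counit}
 \Phi\Psi(M)\xrightarrow{\ \sim\ }M\quad\text{for every $*$-extension $M$.}
\end{equation}
Put $\OO'=\Psi(\sh D_-)$. By Lemma~\ref{weights} and \eqref{eq:counit}, the cone of $\OO\to\OO'$ lies in $\ker\Phi$. We must show that it is zero.

For a field-valued point $y$ of $\LS$, let $k_y\in\QC(\LS)$ be the direct image of its field. Call $y$ \emph{automorphic} if $\Phi(k_y)\neq0$. Any $\sh N\otimes k_y$ is a sum of shifts of $k_y$, so
\begin{equation}\label{eq:fibers}
 \text{an object of $\ker\Phi$ has zero fiber at every automorphic point.}
\end{equation}
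We proceed by induction on the semisimple rank. Thus we assume that $\OO=\OO'$ for all proper Levi subgroups of $G$ and all curves.

\section{Reduction to semisimple local systems}

\begin{lem}\label{completeness}
If $\sh N\in\QC(\LS)$ has zero fiber at every semisimple field-valued point, then $\Hom(\sh N,\sh F)=0$ for every bounded coherent complex $\sh F$.
\end{lem}

\begin{proof}
By d\'evissage and a \v Cech cover of $\MM$, we may replace $\LS$ by a classical stack $\on{Spec}(A)/G$ and take $\sh F$ to be a sheaf. Put $B=A^G$. By noetherian induction, we may assume that $\sh F$ is killed by a prime $\lie p\subset B$, and that the lemma holds for sheaves supported over proper closed subsets of $V(\lie p)$. Then each element of $B\setminus\lie p$ acts invertibly on $\Hom(\sh N,\sh F)$. So this complex equals $\Hom(\sh N,\sh F^{\lie p})$, where $\sh F^{\lie p}=\Hom_B(B_{\lie p},\sh F)$. Like all limits on our stack, $\sh F^{\lie p}$ is computed separately on each $G$-isotypic component.

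The fiber over $\lie p$ has a unique closed point $y$, which is semisimple. Let $J\subset A$ be the ideal of its closure. The support of $\bigcap_nJ^n\sh F_{\lie p}$ is closed in the fiber and misses $y$, so this intersection is zero. Each isotypic component of $\sh F_{\lie p}$ is finite-dimensional over the residue field of $\lie p$. Hence any given isotypic component of $J^n\sh F$ is killed by an element of $B\setminus\lie p$ once $n$ is large. It follows that
\begin{equation*}
 \sh F^{\lie p}=\varprojlim_n\,(\sh F/J^n\sh F)^{\lie p}.
\end{equation*}
Finally, $\Hom(\sh N,(\sh F/J^n\sh F)^{\lie p})=\Hom(\sh N_{\lie p},\sh F/J^n\sh F)$. This vanishes, since $\sh N_{\lie p}\otimes_AA/J$ is the restriction of $\sh N$ to the orbit $y$.
\end{proof}

\section{Reducible local systems}

\begin{lem}\label{levi}
Let $L$ be a Levi subgroup of $G$ and $r$ a perfect complex on $\LS_G$. If $r$ kills $\sh D_-$, then its pullback $r_L$ to $\LS_L$ acts by zero on $\cat D_-(\Bun_L)$.
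\end{lem}

\begin{proof}
Let $P$ be a parabolic subgroup with Levi factor $L$ and nilradical $\lie n$, and consider
\begin{equation*}
 \Bun_G\xleftarrow{\ p\ }\Bun_P\xrightarrow{\ q\ }\Bun_L,\qquad \iota\colon\Bun_L\to\Bun_G.
\end{equation*}
The twistings for $G$ and $L$ differ by the line bundle $\det R\Gamma(\lie n_E\otimes\Omega_X^{1/2})$. We use it to identify them, with the usual cohomological shifts on components, as in the normalization of the Jacquet functor $J$ \cite[\S9.4]{GL}.

Let $N$ be a $*$-extension on $\Bun_L$, and $\sh S$ a spherical module over $X^I$. By base change, $\iota^!(\sh S*p_*q^!N)$ is computed at an $L$-bundle $F$ by integrating over the following pairs: a modification $E'$ of $E=\iota(F)$, and a $P$-reduction of $E'$. The pairs whose reduction agrees generically with that of $E$ form a closed subspace, a twisted copy of $\Gr_P$. Cohomology with support in it gives a map
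\begin{equation*}
 J(\sh S)*N\to\iota^!(\sh S*p_*q^!N),
\end{equation*}
natural in $\sh S$ and compatible with the diagonals of $X^I$. By Theorem~\ref{satake} this is a transformation between two functors on $\Rep(G)_\Ran$. Both factor through the localization $\QC(\LS_G)$, by Theorem~\ref{spectral action} for $L$ and for $G$. So it descends to a natural map
\begin{equation*}
 \tau_r\colon r_L*N\to\iota^!(r*p_*q^!N).
\end{equation*}

Fix a quasi-compact open $U\subset\Bun_L$ and a point $x\in X$. For $z\in\Lambda^\sharp$ central in $L$, let $U^z$ be the translate of $U$ by $\OO(zx)$. We claim that if $r$ is perfect and $z$ is sufficiently positive on the roots of $\lie n$, then $\tau_r$ is an isomorphism over $U^z$ for all $N\in\cat D_-(U^z)$.

The complexes $r$ with this property form a thick subcategory, so we may take $r$ tautological. Then the modifications have poles of bounded order. They give maps $\lie n_{E'}\to(\lie g/\lie n)_E(D')$, where $D'$ has bounded degree. The slopes of the source tend to infinity with $z$, while those of the target stay bounded above. So these maps vanish, and the two reductions agree generically. The closed subspace is then everything, which proves the claim.

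Now suppose that $r$ kills $\sh D_-$. It has finite range, so it acts by zero as in Corollary~\ref{quotient}. Hence $r_L*N$ vanishes on $U^z$ for all $N\in\cat D_-(U^z)$. Translation by $z$ is the action of a line bundle on $\LS_L$, and so commutes with $r_L$. The same therefore holds with $U$ in place of $U^z$. Since $U$ is arbitrary and $r_L$ has finite range, $r_L$ acts by zero.
\end{proof}

\begin{prop}\label{reducible}
Every reducible semisimple point of $\LS$ is automorphic.
\end{prop}

\begin{proof}
All our constructions commute with extension of the ground field, and the algebraic closure of a finitely generated extension of $\C$ is isomorphic to $\C$. So we may assume that $y$ is a $\C$-point, and hence closed. Let $r$ be a Koszul complex with support $y$. It is a finite extension of sheaves on the residual gerbe. Each of these is a summand of a sum of copies of $k_y$, because the stabilizer of $y$ is reductive.

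If $\Phi(k_y)=0$, it follows that $\Phi(r)=0$. By Lemma~\ref{levi} and the inductive hypothesis, $r_L=\Psi\Phi(r_L)=0$ for every proper Levi subgroup $L$. This is impossible, since $y$ comes from some $\LS_L$.
\end{proof}

\section{Irreducible local systems}

We will produce a family of eigensheaves, and show that its members cannot disappear under specialization. For a coherent family $M$ of $D$-modules over a base $S$, let $\SSu(M)$ be the union of the characteristic varieties of its cohomology modules, taken relative to $S$. Let $\Nilp\subset T^*\Bun_G$ be the global nilpotent cone, which is Lagrangian \cite{Gi}. The next lemma adapts to twisted families the argument of \cite[\S20]{AGKRRV}.

\begin{lem}\label{nilpotent}
Let $S$ be a smooth affine variety and let $M\in\cat D_-(\Bun_G)\otimes\QC(S)$ be coherent. Suppose that for each irreducible $V$, every covector in the singular support of $\sh E_V*M$ on $\Bun_G\times X$ has zero component along $X$. Then $\SSu(M)\subset\Nilp\times S$.
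\end{lem}

\begin{proof}
Suppose $(E',\varphi,s)\in\SSu(M)$, with $\varphi(x)$ not nilpotent for some $x\in X$. Let $L$ be the centralizer of the semisimple part of $\varphi(x)$. Trivialize $E'$ on the formal disc at $x$ so that $\varphi$ takes values in $\lie l$. Choose $\lambda\in\Lambda^\sharp$, central in $L$, with $\langle\lambda,\varphi(x)\rangle\neq0$. Let $E$ be the modification of $E'$ by $t^\lambda$. Then $\varphi$ is regular on $E$ as well.

For a suitable $V$ we have $\sh E_V*M=h_{1*}N$. Here $N$ is the twisted product of $\sh S_V$ and $M$, on the closure of the stratum $\sh H^\lambda$ of the Hecke stack. The proper map $h_1$ records $(E,x)$, and we let $h_2$ record $E'$. Our modification is a point $z_0\in\sh H^\lambda$. Put
\begin{equation*}
 p=(E,\varphi,x,\xi,s),\qquad \xi=\pm\langle\lambda,\varphi(x)\rangle\neq0,
\end{equation*}
with the sign for which $h_1^*(\varphi,\xi)=h_2^*\varphi$ at $z_0$. We show that $p\in\SSu(h_{1*}N)$, contrary to hypothesis.

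Let $B$ be the set of points of $h_1^{-1}(E,x)$ at which $h_1^*p\in\SSu(N)$. Then $z_0$ is isolated in $B$. Indeed, $N$ is smooth along the $G(\widehat\OO)$-orbits in the fibers of $h_2$. So at a point of $B$ the covector $\varphi$ annihilates such an orbit, which means that $\varphi$ is regular on the modified bundle. Since $\on{ad}\varphi$ is invertible on $(\lie g/\lie l)(\widehat\OO)$, the Iwasawa decomposition shows that the modification lies in $\Gr_L$. Any other coweight congruent to $\lambda$ modulo the coroots of $L$ is longer than $\lambda$. So the component of $\Gr_L$ through $z_0$ meets the support of $\sh S_V$ only in $z_0$.

We now use a formal version of Kashiwara's microlocal direct image \cite[\S4]{Ka}. Take a smooth affine chart $Y$ of $\Bun_G\times X$ on which the twisting is trivial, and embed the support of $N$ over $Y$ in $Y\times\Prj^a$. Let $A$ be the Rees algebra of $\sh D_Y\otimes\OO_S$, with parameter $\hbar$, and let $\lie m\subset A$ be the maximal ideal of $p$. For a coherent module $Q$, let $\mu(Q)$ be obtained by completing a Rees module of $Q$ at $\lie m$ and inverting $\hbar$. The functor $\mu$ is exact, and $\mu(Q)\neq0$ exactly when $p\in\SSu(Q)$.

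Compute $h_{1*}N$ by the relative de Rham complex of a Rees model of $N$. Modulo $\hbar$, this is the Koszul complex of $\on{gr}N$ for the symbols of the vector fields along the fibers. So its derived tensor product with any $A/\lie m^k$ is supported on $B$. The isolated point $z_0$ therefore contributes a direct summand to $\mu(h_{1*}N)$. This summand depends only on $N$ near $z_0$, and is compatible with the truncation triangles of $N$.

Near $z_0$, the cohomology modules of $N$ are the $h_2^*H^i(M)$ on $\sh H^\lambda$, up to a common shift. On $h_2^*T^*\Bun_G$, the symbols along the fibers of $h_1$ are the components of the vector field which the Higgs field defines on $\Gr_G^\lambda$. This field has a nondegenerate zero at $t^\lambda$, because the tangent space there involves only roots outside $L$. So the symbols are part of a system of relative coordinates over $T^*\Bun_G\times X$, and form a regular sequence on $h_2^*\on{gr}H^i(M)$.

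Before $\hbar$ is inverted, the contribution of $H^i(M)$ is thus an $\hbar$-complete complex whose reduction is concentrated in one degree. It is therefore an $\hbar$-torsion-free module in that degree, and it is nonzero if $(E',\varphi,s)\in\SSu(H^i(M))$. Different $i$ contribute in different degrees, so $\mu(h_{1*}N)\neq0$.
\end{proof}

\begin{lem}\label{specialization}
Let $Y$ be a smooth connected affine variety, $\Lambda\subset T^*Y$ a closed subset of dimension $\dim Y$, and $A$ a local ring of a smooth variety. Let $N$ be a coherent complex of $\sh D_Y\otimes A$-modules with $\SSu(N)\subset\Lambda\times\on{Spec}A$. If the generic fiber of $N$ is nonzero, then so is its closed fiber.
\end{lem}

\begin{proof}
Dividing by regular parameters one at a time, we reduce to the case of a discrete valuation ring with uniformizer $t$. If the closed fiber vanishes, then $t$ acts invertibly on some nonzero cohomology module $H$. Choose a good filtration on $H$. By Bernstein's inequality on the generic fiber, the support of $\on{gr}H$ contains $\Lambda_0\times\on{Spec}A$ for some component $\Lambda_0$ of $\Lambda$.

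Localize at the generic point of $\Lambda_0$ in the closed fiber. There $\on{gr}H$ has dimension one and $t$ is a parameter, so $\on{coker}(t)$ has strictly greater length than $\ker(t)$. But these two modules form the first page of the spectral sequence of the filtered complex $H\xrightarrow{t}H$, which converges to zero after finitely many pages. This is a contradiction.
\end{proof}

\begin{prop}\label{irreducible}
Let $Y$ be a component of $\LS$ with $\Phi(\OO_Y)\neq0$. Then every irreducible point of $Y$ is automorphic.
\end{prop}

\begin{proof}
We first show that $\OO'$ has nonzero fiber at the generic point of $Y$. The $k_y$ generate $\QC(Y)$ as an ideal: this holds on the scheme $R$ by \cite{Ne}, and $\OO_{R/G}$ is a summand of the direct image of $\OO_R$. So some $y\in Y$ is automorphic. Let $(A,\lie m)$ be the local ring of $R$ at a point over $y$. By \eqref{eq:fibers}, $A/\lie m^n\cong\OO'\otimes A/\lie m^n$ for all $n$. Hence $A\to H^0(\OO'\otimes A)$ is injective, and it remains so at a minimal prime. Since $Y$ is irreducible, this proves the assertion.

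Let $\widetilde S\to Y\cap\LS^\irr$ be a connected smooth affine chart. Its classical truncation $S$ is smooth, so there is a retraction $\widetilde S\to S$. The resulting map $u\colon\widetilde S\to\LS\times S$ is affine and of finite Tor-dimension. Decompose $u_*\OO=\bigoplus_\chi\sh K_\chi$ by characters of the connected center of $G$. Since irreducible points are stable, each $\sh K_\chi$ is coherent, and hence perfect. Put
\begin{equation*}
 M=u_*\OO*\sh D_-=\bigoplus_\chi\sh K_\chi*\sh D_-\in\cat D_-(\Bun_G)\otimes\QC(S).
\end{equation*}
Each summand is coherent. It lives on components of $\Bun_G$ whose degree modulo torsion is $\nu^{-1}(\chi)$, up to a universal sign, as one checks on tautological objects. So $M$ is coherent.

By the projection formula, $\sh E_V*M=\sh E_V|_{\widetilde S}\otimes_{\OO_{\widetilde S}}M$. Its cohomology modules are $\sh E_V|_S\otimes_{\OO_S}H^i(M)$, where $\sh E_V|_S$ is a family of vector bundles with connection on $X$. By Lemma~\ref{nilpotent}, $\SSu(M)\subset\Nilp\times S$.

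For $\sh K$ perfect on $\LS\times S$ we have $\Gamma(\Bun_G,\sh K*\sh D_-)=\Gamma(\LS,\sh K\otimes\OO')$ as $\OO_S$-modules, compatibly with localization on $S$. (It suffices to check this for $\sh K=r\boxtimes\OO_S$.) Summing over the $\sh K_\chi$ gives $\OO'|_{\widetilde S}$, which is generically nonzero. So $M$ has nonzero generic fiber over $S$. By Lemma~\ref{specialization}, its fiber at every point $s\in S$, closed or not, is nonzero. That fiber is a finite extension of shifts of $\Phi(k_s)$.
\end{proof}

\section{The main theorem}

\begin{prop}\label{unit}
The map $\OO\to\OO'$ is an isomorphism.
\end{prop}

\begin{proof}
Let $Y$ be a component of $\LS$. If $\Phi(\OO_Y)=0$, then $\OO'|_Y=\Psi\Phi(\OO_Y)=0$. Otherwise every semisimple point of $Y$ is automorphic, by Propositions~\ref{reducible} and~\ref{irreducible}. Let $\sh N\in\ker\Phi$ be the cone of $\OO_Y\to\OO'|_Y$. We have $\Hom(\sh N,\OO_Y)=0$ by \eqref{eq:fibers} and Lemma~\ref{completeness}, and $\Hom(\sh N,\OO')=0$ by adjunction. So $\Hom(\sh N,\sh N)=0$, and $\OO'|_Y=\OO_Y$.

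It remains to exclude the first case. By \eqref{eq:counit}, $H^0\End(\sh D_-)=H^0\End(\OO')$. This ring has one primitive idempotent for each component of the second kind. By Lemma~\ref{weights}, it has at least as many as there are torsion elements in $\pi_1(G)$. That is the total number of components of $\LS$.
\end{proof}

This completes the induction. We now pass to the positive level. Inversion on the loop group exchanges the two levels, and takes the Hecke functors at level $\kappa_-$ to their transposes at level $\kappa_+$. We normalize the Satake functor at level $\kappa_+$ in this way, so that
\begin{equation}\label{eq:transpose}
 \langle r*M,N\rangle=\langle M,r*N\rangle
\end{equation}
whenever $r$ is compact and one of $M,N$ is a $*$-extension.

\begin{thm}\label{main theorem}
Let $G$ be a connected reductive group, $X$ a curve of genus at least two, and $b$ a cointegral form.
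\begin{enumerate}
\item The Hecke actions on $\cat D_\pm(\Bun_G)$ factor through $\QC(\LS_G)$.
\item The functor $\Psi$ embeds the category of $*$-extensions of level $\kappa_-$ fully faithfully in $\QC(\LS_G)$, and $\Psi(r*\sh D_-)\cong r$ for every perfect complex $r$.
\item The functor
\begin{equation*}
 \Phi_+\colon\QC(\LS_G)\to\cat D_+(\Bun_G),\qquad\sh F\mapsto\sh F*\sh D_+
\end{equation*}
is fully faithful and preserves compactness. It takes $\sh E_{V,x}$ to $\ind(\sh V_x)$, and its image contains every $*$-extension.
\item If $G$ is semisimple, then $\Phi_+$ induces an equivalence
\begin{equation*}
 \QC(\LS_G^\irr)\cong\cat D_+(\Bun_G)\otimes_{\QC(\LS_G)}\QC(\LS_G^\irr).
\end{equation*}
In particular, the category of Hecke eigensheaves with a given irreducible eigenvalue is equivalent to that of complexes of vector spaces.
\end{enumerate}
\end{thm}

\begin{proof}
For (1): the negative level is Theorem~\ref{spectral action}. By \eqref{eq:transpose}, the compact objects $\bigwedge^NC_m$ of its proof also act by zero at the positive level.

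For (2): combine \eqref{eq:counit} with Proposition~\ref{unit}.

For (3): by \eqref{eq:pairing} and Lemma~\ref{weights}, $\Gamma(U,M)=\langle M,\sh D_-\rangle$ for all large $U$. So $\sh D_+$ is compact. Since $\QC(\LS)$ is rigid, $\Phi_+$ has a linear, colimit-preserving right adjoint $\Psi_+$. For perfect $r$ we have
\begin{equation}\label{eq:positive adjoint}
 \Gamma(\LS,r\otimes\Psi_+M)=\langle r*M,\sh D_-\rangle=\langle M,\Phi(r)\rangle.
\end{equation}
When $M=\sh D_+$, the right side is $\Gamma(\Bun_G,\Phi(r))$, which by (2) is $\Gamma(\LS,r)$. So the algebra $\Psi_+(\sh D_+)$ is isomorphic to $\OO$ as an object. Its unit and multiplication are then mutually inverse elements of the commutative ring $H^0\End(\OO)$. Hence $\Phi_+$ is fully faithful.

By Corollary~\ref{quotient}, for a $*$-extension $N$ we have
\begin{equation*}
 \langle\sh E_{V,x}*\sh D_+,N\rangle=\Hom(\sh E_{V^*,x}*\sh D_-,N)=\Gamma(\Bun_G,\sh V_x\otimes N).
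\end{equation*}
This identifies $\Phi_+(\sh E_{V,x})$ with $\ind(\sh V_x)$. Next, \eqref{eq:positive adjoint} says that the restriction of $\Psi_+$ to $\cat D_+(U)$ is the transpose of $\Phi_U$. The latter is a localization which preserves compactness, so its transpose is fully faithful. Thus $\Phi_+\Psi_+M\to M$ is an isomorphism over $U$ whenever $M\in\cat D_+(U)$. Enlarging $U$, we see that it is an isomorphism.

For (4): let $e$ be the direct image of the structure sheaf of $\LS^\irr$. We must show that $e*M$ is in the image of $\Phi_+$ for every $M$. The object $e$ is pulled back from the quasi-projective scheme $\MM$, so it lies in the localizing subcategory generated by one perfect complex. It therefore has finite range and satisfies \eqref{eq:transpose}.

The stack $\LS^\irr$ has finite diagonal, so $\QC(\LS^\irr)$ has a single compact generator \cite{HR}. After adding its shift, this generator extends to a perfect complex on $\LS$. Hence all of $e\otimes\QC(\LS)$ lies in the localizing subcategory generated by one perfect complex, and $\Phi$ takes it into a single $\cat D_-(U)$. By \eqref{eq:counit}, $e*N\in\cat D_-(U)$ for every $*$-extension $N$. Transposing, we get $e*M=e*j_*j^*M$, where $j$ is the inclusion of $U$. By (3), this is in the image of $\Phi_+$.
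\end{proof}

\part{Connections}

We end by comparing Theorem~\ref{main theorem} with the conjectures that led to it.

\section{Relation to the conjecture of Gaitsgory--Lysenko}

Part (1) of the theorem is the metaplectic vanishing conjecture of \cite[\S9.6]{GL} for the gerbes of cointegral levels. It is also the hypothesis under which the last results of \cite{Bo1} are proved. In the untwisted case, the spectral action is obtained from localization at the critical level and the Feigin--Frenkel isomorphism \cite{Ga1,ABC}. Away from the critical level that center is absent, and Lemma~\ref{uniform bound} takes its place.

\section{Relation to the quantum Langlands correspondence}

The quantum Langlands conjecture \cite{Ga2} matches the level $\kappa_\crit+b$ for $G$ with the level $\check\kappa=\check\kappa_\crit-b^{-1}$ for ${}^LG$. It should take the vacuum Poincar\'e sheaf of ${}^LG$ to $\sh D_+$.

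\begin{cor}
Let $G$ be semisimple and $b$ cointegral. There is a fully faithful $\QC(\LS_G)$-linear functor
\begin{equation*}
 \cat D_{\check\kappa}(\Bun_{{}^LG})^{\mathrm{temp}}\to\cat D_{\kappa_\crit+b}(\Bun_G)
\end{equation*}
which takes the vacuum Poincar\'e sheaf to $\sh D_+$. Its image contains every $*$-extension, and it is an equivalence over $\LS_G^\irr$.
\end{cor}

\begin{proof}
The even integral form $b^{-1}$ comes from a line bundle on $\Bun_{{}^LG}$, which identifies the level $\check\kappa$ with the critical level. By \cite{GR}, the tempered category at that level is $\QC(\LS_G)$, and the vacuum Poincar\'e sheaf corresponds to $\OO$. Compose with $\Phi_+$.
\end{proof}

When ${}^LG$ is simple and simply connected, this covers every integral level below the critical one. The Hecke functors on the two sides are indexed by the same group, which is the coincidence observed at the end of \cite{Re}.

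\section{Relation to the untwisted correspondence}

Let $G$ be of type $E_8$, and $b$ its basic form. Then $b$ is both integral and cointegral, so $\cat D_+(\Bun_G)$ is the category of ordinary $D$-modules. Part (4) of the theorem becomes the geometric Langlands equivalence for $E_8$ over the irreducible locus. That statement is contained in \cite{GR}, but the proof here is different: multiplicity one comes directly from Corollary~\ref{quotient}.

\section{The full correspondence}\label{s:remains}

As in \cite{AG}, one does not expect $\Phi_+$ to be essentially surjective. Part (2) does give a spectral embedding of every category $\cat D_-(U)$. To complete the correspondence at cointegral levels, one should identify the images of the objects that are compact in $\cat D_-(U)$ for all large $U$. The expected answer is the category of coherent complexes with nilpotent singular support. We have shown that these images include all perfect complexes. To go further would require an exact compatibility of $\Psi$ with Eisenstein series, of which Lemma~\ref{levi} gives only the leading term. We have not proved this.

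At other rational levels, the Satake category gives only part of the Kazhdan--Lusztig category, and the difference is governed by the small quantum group. Theorem~\ref{local equivalence} fails there, and our method does not apply as it stands.

\end{document}
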